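\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\Acal{{\mathcal A}}
\def\Bcal{{\mathcal B}}
\def\Ccal{{\mathcal C}}
\def\Dcal{{\mathcal D}}
\def\Gcal{{\mathcal G}}
\def\Hcal{{\mathcal H}}
\def\Ocal{{\mathcal O}}
\def\Pcal{{\mathcal P}}
\def\Scal{{\mathcal S}}
\def\Ucal{{\mathcal U}}
\def\Vcal{{\mathcal V}}
\def\Wcal{{\mathcal W}}
\def\Zcal{{\mathcal Z}}
\def\CC{{\mathbb C}}
\def\DD{{\mathbb D}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}

\begin{document}

\title{On Lagrangian fourfolds in simple abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a $5$--dimensional family of abelian eightfolds whose very general member is simple and contains a Lagrangian subvariety. This subvariety is an immersed smooth fourfold with $q=8,\ \chi=28$ and ample cotangent bundle, and its only singularities are $40$ transverse double points. This solves, for immersed submanifolds, a problem of Amerik and Campana.
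\end{abstract}
\maketitle

\section*{Introduction}

Let $A$ be a complex abelian variety of dimension $2n$ and let $\sigma$ be a \emph{symplectic form} on it, i.e.\ a non--degenerate holomorphic $2$--form. A subvariety of $A$ is \emph{Lagrangian} if it has dimension $n$ and $\sigma$ vanishes on its smooth locus. Likewise, an immersion $f:L\to A$ of a compact complex $n$--fold is \emph{Lagrangian} if $f^*\sigma=0$.

Curves on abelian surfaces, suitable subtori, and products of these are obvious examples. Lagrangian surfaces with no pencil of genus at least $2$ were found by Bogomolov and Tschinkel \cite{BT}, and by Bastianelli, Pirola and Stoppino \cite{BPS}. In these examples the abelian fourfold is not simple. Part of their interest is topological: the class of $\sigma$ lies in the kernel of the cup product $\wedge^2H^1(L,\CC)\to H^2(L,\CC)$, and this forces $\pi_1(L)$ to be non--abelian (see \cite{ABCKT}).

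Simple abelian varieties are much harder to deal with. For $n\ge 2$, a very general polarized abelian variety has no Lagrangian subvariety \cite[\S 5.1]{AC}. Schoen \cite{Schoen} discovered Lagrangian surfaces in certain simple abelian fourfolds. As far as we know, no Lagrangian subvariety of a simple abelian variety, smooth or singular, has been found for $n\ge 3$. In \cite[\S 5]{AC} Amerik and Campana pose the problem of finding Lagrangian submanifolds in simple abelian varieties of dimension at least $6$, if there are any. We prove:

\begin{thm}[Theorem \ref{thm:main}]
There is a $5$--dimensional family of polarized abelian eightfolds whose very general member $A$ is simple and admits a Lagrangian immersion $f:L\to A$ of a smooth connected projective fourfold. The map $f$ is an embedding except for $40$ transverse double points. The cotangent bundle of $L$ is ample, and $L$ has invariants $q=8,\ \chi=28,\ K^4=10752,\ e=384$.
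\end{thm}

So the existence problem has a positive answer for subvarieties, and even for immersed submanifolds. The $40$ double points persist under small deformations, and we do not settle whether an \emph{embedded} smooth example exists.

Like Schoen's surfaces, $L$ is a smoothing of a variety with two components. If $S\subset B$ is a general Schoen surface, we exhibit in $B\times B$ two copies of $S\times S$ which are Lagrangian for the same symplectic form. The main point is that they meet along a threefold $Z$, although the expected dimension of their intersection is zero. We find $Z$ by computing the Fourier--Mukai transform of a square root of $K_S$. Its smoothness follows from the description of the canonical map of $S$ due to Ciliberto, Mendes Lopes and Roulleau \cite{CMR}. When the two components are smoothed along $Z$, the variety $B\times B$ gains a fifth modulus and becomes simple.

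In \S\ref{sec:prel} we prove a smoothing criterion and describe the families of abelian varieties to which it is applied. In \S\ref{sec:Schoen} we collect the properties of Schoen surfaces that we need. The construction is carried out in \S\ref{sec:constr}.

\subsection*{Notation}
We work over $\CC$. For a smooth projective variety we write $K$ for the canonical class, $q=h^1(\Ocal)$, $\chi=\chi(\Ocal)$, and $e$ for the topological Euler number. Bases of families are germs, and are shrunk when needed. In a smooth family we identify the cohomology groups of the fibres. Classes in $H^2$ of a torus are viewed as alternating forms on $H_1$. \emph{Very general} means outside a countable union of proper analytic subsets.

\section{Preliminaries}\label{sec:prel}

\subsection{Lagrangian varieties with normal crossings}
By a theorem of Voisin \cite{Voisin}, a Lagrangian submanifold follows the deformations of the ambient manifold as long as the symplectic class vanishes on it. Locally trivial deformations in the normal crossing case are treated in \cite{Lehn}; see also \cite{HLL} for smoothings of Lagrangian subvarieties. We need a variant for two components, which we prove by adapting Voisin's argument.

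Let $\Acal\to M$ be a family of complex tori of dimension $2n$ over a smooth germ $(M,0)$, with a relative symplectic form $\sigma$. Let $V_1,V_2\subset A_0$ be connected projective Lagrangian submanifolds. Let $Z$ be a connected component of the scheme $V_1\cap V_2$, and assume it is smooth of dimension $n-1$.

Denote by $V$ the union of $V_1$ and $V_2$ glued along $Z$ only. Gluing tubular neighbourhoods of $V_1,V_2$ in $\Acal$ near $Z$, we get a manifold $\Ucal\supset V$ with a local isomorphism $\Ucal\to\Acal$. Let $\Hcal$ be the germ at $V$ of the space of Lagrangian subspaces of the fibres of $\Ucal\to M$. It is the closed subspace of the relative Douady space over which the ideal sheaf is stable under the Poisson bracket.

\begin{prop}\label{prop:smooth}
Assume that:
\begin{enumerate}
\item[(i)] $H^1(V_1,\CC)\to H^1(Z,\CC)$ is surjective;
\item[(ii)] $c_1(N_{Z|V_1})\neq 0$ in $H^2(Z,\CC)$;
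\item[(iii)] $[\sigma_m]|_{V_i}=\gamma_i(m)[Z]$ in $H^2(V_i,\CC)$, for some functions $\gamma_1,\gamma_2$ on $M$.
\end{enumerate}
Then $\Hcal$ is smooth over $M$. Let $\Vcal\to M$ be the family given by a section of $\Hcal$. Over any disc through $0$ along which $\gamma_1'(0)\ne 0$, the total space and the non--central fibres of $\Vcal$ are smooth.
\end{prop}

\begin{proof}
Near a point of $Z$ there are coordinates in which
\[
\sigma=dy\wedge dx+\sum_{k=1}^{n-1} dp_k\wedge dq_k,\qquad V_1=\{y=p=0\},\qquad V_2=\{x=p=0\}.
\]
To find them, write $V_2$ as the graph of a differential over $V_1$ and use the Morse--Bott lemma. In particular $\sigma$ puts $N_{Z|V_1}$ and $N_{Z|V_2}$ in duality.

Contraction with $\sigma$ identifies the normal sheaf $N_V$ with the sheaf of logarithmic $1$--forms, which is locally generated by $dx/x=-dy/y$ and the $dq_k$. A closed logarithmic form is locally $c\,dx/x+d\psi$, with $c\in\CC$ and $\psi\in\Ocal_V$. So the sheaf $\Ccal$ of closed forms sits in the residue sequence
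\begin{equation}\label{eq:res}
0\to \Ocal_V/\CC\to \Ccal\to \CC_Z\to 0 .
\end{equation}

We claim that a Lagrangian deformation $V_R$ over an Artin ring $R$ has, along $Z$, local equations
\begin{equation}\label{eq:local}
xy=u,\quad p=0,\qquad\text{with } u\in\mathfrak m_R,
\end{equation}
in suitable relative Darboux coordinates. Assume this for $R$, and let $R'\to R$ be a small extension over $M$, with kernel $\CC\epsilon$. Lifting the coordinates and $u$, we get local Lagrangian liftings of $V_R$. Any other local lifting differs from such a one by a section of $N_V$, and it is Lagrangian if and only if this section is closed, as one checks on the dense open set $V-Z$. Adding $c\,dx/x+d\psi$ amounts to replacing $u$ with $u+c\epsilon$ and applying the Hamiltonian flow of $\pm\epsilon\psi$. The claim follows by induction.

Note that $2\pi i u$ is the period of any local primitive of $\sigma$ along a meridian of $Z$ in $V_1$. Hence $u$ is the same at all points of $Z$, and we may use a single lifting of $u$ everywhere. Then the differences of the local liftings have no residue, and define a class $\mathfrak o\in H^1(V,\Ocal_V/\CC)$. We must show that $\mathfrak o$ dies in $H^1(V,\Ccal)$.

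By the Mayer--Vietoris sequences and Hodge theory on $V_1,V_2,Z$, the map $H^1(V,\CC)\to H^1(V,\Ocal_V)$ is onto. Together with (i), this gives inclusions
\begin{equation}\label{eq:incl}
H^1(V,\Ocal_V/\CC)\subset H^2(V,\CC)\subset H^2(V_1,\CC)\oplus H^2(V_2,\CC).
\end{equation}
Along $V-Z$ choose local primitives $\eta_\alpha$ of $\sigma$ over $R'$ which vanish on the local liftings, and write $\eta_\alpha-\eta_\beta=dg_{\alpha\beta}$ with $g_{\alpha\beta}$ vanishing on $V_R$. On the liftings one has $g_{\alpha\beta}=\epsilon\psi_{\alpha\beta}$, and $(\psi_{\alpha\beta})$ represents $\pm\mathfrak o$. On the other hand, the coboundary of $(g_{\alpha\beta})$ is a cocycle of constants representing $\pm[\sigma]\in H^2(V-Z,R')$. This class is zero by (iii).

Therefore $\mathfrak o=(b_1[Z],b_2[Z])$ in \eqref{eq:incl}, for some $b_1,b_2\in\CC$. The two components agree on $Z$, so $b_2=-b_1$ by (ii). But the connecting map of \eqref{eq:res} sends $1\in H^0(\CC_Z)$ to $\pm2\pi i([Z],-[Z])$. Thus $\mathfrak o$ dies in $H^1(V,\Ccal)$, and $\Hcal$ is smooth over $M$.

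Finally, let $t$ be a coordinate on a disc as in the statement. Modulo $t^2$ we have $u=ct$ in \eqref{eq:local}. If $c=0$, then $V_1$ deforms to first order as a Lagrangian submanifold, so $\gamma_1'(0)=0$. Hence $c\neq 0$, and the last assertion follows.
\end{proof}

\subsection{Clifford algebras and abelian varieties}
The next lemma is a form of the Kuga--Satake construction \cite{KS}; compare \cite{KSV}.

\begin{lem}\label{lem:cliff}
Let $A_0$ be an abelian variety with an ample class $H\in H^2(A_0,\QQ)$. Let $\Lambda\subset H^2(A_0,\QQ)$ be a Hodge substructure of rank $r$, such that $\Lambda^{2,0}$ is spanned by a symplectic form $\sigma_0$. Assume that, for every $\lambda\in\Lambda$, the square of the endomorphism $\hat\lambda=H^{-1}\lambda$ of $H_1(A_0,\QQ)$ is a scalar $\mathfrak q(\lambda)$. Let $M$ be the germ at $\sigma_0$ of the quadric $\mathfrak q=0$ in $\PP(\Lambda_\CC)$.

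Then $(A_0,H)$ deforms to a family $(A_\sigma,H)_{\sigma\in M}$ with $r-2$ moduli, where the $(0,1)$--tangent space of $A_\sigma$ is $\ker\sigma$. On $A_\sigma$ the form $\sigma$ is symplectic, and $\Lambda$ is a Hodge substructure with $\Lambda^{2,0}=\CC\sigma$. If $(r,\dim A_0)$ is $(6,4)$ or $(7,8)$, the very general $A_\sigma$ is simple.
\end{lem}

\begin{proof}
For the metric defined by $H$, the operator $\hat\lambda$ is symmetric if $\lambda$ is real of type $(1,1)$, and skew if $\lambda$ is real of type $(2,0)+(0,2)$. So $\mathfrak q$ has signature $(r-2,2)$.

For $\sigma\in M$ we have $\hat\sigma^2=0$ and, by semicontinuity of the rank, $\ker\hat\sigma=\operatorname{im}\hat\sigma$. This subspace is $H$--isotropic and transverse to its conjugate, so it defines an abelian variety $A_\sigma$ polarized by $H$. If $\lambda',\lambda''$ are the real and imaginary parts of $\sigma$, the complex structure is $\pm\hat\lambda'\hat\lambda''/\mathfrak q(\lambda')$. It commutes with $\hat\lambda$ whenever $\lambda$ is orthogonal to $\lambda',\lambda''$, so such $\lambda$ have type $(1,1)$. In particular the periods of $A_\sigma$ determine $\sigma$.

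If the very general $A_\sigma$ is not simple, there is a non--zero proper subspace of $H_1(A_0,\RR)$ which is stable under all these complex structures. The planes $\langle\lambda',\lambda''\rangle$ fill an open subset of the Grassmannian, so this subspace is a module over the even Clifford algebra of $\Lambda_\RR$. This algebra is $M_4(\CC)$ in signature $(4,2)$ and $M_4(\mathbb H)$ in signature $(5,2)$. Its non--zero modules have real dimension at least $8$ and $16$ respectively, a contradiction.
\end{proof}

\section{Schoen surfaces}\label{sec:Schoen}

We recall the construction of \cite{Schoen} in coordinates suited to our purposes. Let $C$ be a curve of genus $2$ with simple Jacobian $J$. Embed $C$ in $J$ so that a Weierstrass point $o$ goes to the origin. Then $C=-C$, and we let $\theta$ be the class of $C$. Set
\[
B_0=\{a=(a_1,a_2,a_3)\in J^3 : a_1+a_2+a_3=0\},\qquad \zeta(a)=(a_2,a_3,a_1),
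\]
so that $1+\zeta+\zeta^2=0$. Put $\theta_k=a_k^*\theta$ and $h=\theta_1+\theta_2+\theta_3$. Schoen's reducible surface is $S_0=X\cup Y$, where
\[
X=\{a_1,a_2\in C\}\cong C\times C,\qquad Y=\{a_3=0\}\cong J .
\]
The scheme $E=X\cap Y$ is the smooth curve $\{(c,-c,0):c\in C\}$. Set $F=o\times C+C\times o$ on $X$. Then $K_X=2F$ and $a_3^*C|_X=F+E$.

Let $\Lambda_0\subset H^2(B_0,\QQ)$ be the $6$--dimensional space of classes
\[
\lambda=a_1^*\alpha-a_2^*\alpha+c\,(\theta_1+\theta_2-2\theta_3),\qquad \alpha\in H^2(J,\QQ),\quad \alpha\cdot\theta=0,\quad c\in\QQ .
\]
On the euclidean plane $m_1+m_2+m_3=0$, the quadratic forms $m_1^2-m_2^2$ and $m_1^2+m_2^2-2m_3^2$ correspond to two anticommuting traceless symmetric operators $u,v$. We have $h^{-1}\lambda=\theta^{-1}\alpha\otimes u+c\otimes v$. Its square is a scalar, because so are the squares of $u$, $v$ and $\theta^{-1}\alpha$. Hence Lemma \ref{lem:cliff} gives a family of abelian fourfolds over a $4$--dimensional germ $M_0$, with simple very general member. Since $u$ and $v$ conjugate the rotation $\zeta$ to its inverse, we have
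\begin{equation}\label{eq:bilinear}
\lambda(\zeta x,y)=\lambda(x,\zeta y)\quad\text{for }\lambda\in\Lambda_0,\qquad\text{whereas}\qquad h(\zeta x,y)=h(x,\zeta^{-1}y).
\end{equation}
In particular $\zeta$ acts on all members of the family.

The class $\lambda$ restricts to $2c[E]$ on $Y$ and to $-2c[E]$ on $X$. So Proposition \ref{prop:smooth} applies to $V_1=Y$, $V_2=X$. A global logarithmic $1$--form on $S_0$ has residue zero, because $[E]\ne0$ on $Y$. Therefore
\begin{equation}\label{eq:h0N}
h^0(S_0,N_{S_0})=q(X)+q(Y)-g(E)=4,
\end{equation}
and all sections of $N_{S_0}$ come from translations. It follows that the fixed locus of $-1$ on $\Hcal$ is a section over $M_0$. We get a family of symmetric Lagrangian surfaces, whose general member is smooth.

The smoothings of $S_0$ are the \emph{Schoen surfaces}. We use the following results, from \cite{Schoen} and \cite[Theorem 3.1 and the final remark]{CMR}.

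\begin{thm}\label{thm:known}
The Kuranishi space of $S_0$ is smooth of dimension $4$. Schoen surfaces have $p_g=5,\ q=4,\ K^2=16$. The canonical map of a general Schoen surface is a finite double cover of a surface with $40$ nodes, branched exactly at the nodes.
\end{thm}

Our surfaces have $4$ moduli, since their Albanese varieties do. So they include general Schoen surfaces. From now on we fix a very general disc $\DD\subset M_0$ through the base point, with coordinate $t$, and we denote by $\Scal\subset\Bcal$ the two families over $\DD$. The threefold $\Scal$ is smooth.

\begin{lem}\label{lem:gauss}
Let $S\subset B$ be the fibre over a very general $t\in\DD$, and view the tangent planes of $S$ as subspaces of $T_0B$. Then:
\begin{enumerate}
\item[(i)] $T_xS=T_{x'}S$ only if $x'=\pm x$;
\item[(ii)] $S$ contains exactly $40$ points $x$ with $2x=0$, and $T_xS\cap\zeta T_xS=0$ at each of them.
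\end{enumerate}
\end{lem}

\begin{proof}
Since $B$ is simple and $q(S)=4$, the surface $S$ has no irrational pencil. By the Castelnuovo--de Franchis theorem, the kernel of $\wedge^2H^0(\Omega^1_B)\to H^0(K_S)$ has dimension at most $1$, so this map is onto. Hence the Gauss map is the canonical map, and its involution is $-1$. Theorem \ref{thm:known} gives (i) and the number $40$.

There are $10$ fixed points of $-1$ on $Y-E$. There are $30$ on $X-E$, namely the pairs $(w,w')$ of distinct Weierstrass points. These $40$ points deform along $\DD$, so it suffices to check transversality at them. This is clear on $Y$. At $(w,w')$ the tangent plane is $\{a_1\in\ell,\ a_2\in\ell'\}$, with $\ell\neq\ell'$ lines in $T_0J$. If both $a$ and $\zeta(a)$ belong to it, then $a_2\in\ell\cap\ell'=0$, and then $a_1=-a_3\in\ell\cap\ell'=0$.
\end{proof}

\begin{lem}\label{lem:half}
There is a symmetric line bundle $\Dcal$ on $\Scal$ which restricts to $\Ocal_X(F)$ on $X$ and to $\Ocal_Y(E)$ on $Y$. For $t\ne0$, its restriction $D$ to $S_t$ satisfies $D^{\otimes2}=K_{S_t}$ and $3c_1(D)=h|_{S_t}$ in rational cohomology. Moreover $\Lambda_0$ restricts to zero on $S_t$.
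\end{lem}

\begin{proof}
Both $\Ocal_X(F)$ and $\Ocal_Y(E)$ restrict to $K_E$ on $E$. They glue to a square root of the twisted canonical bundle $\omega_{\Scal/\DD}(X)|_{S_0}$ considered in \cite[\S 3]{CMR}. A square root on the central fibre extends to the family \cite[Lemma 1.2]{CMR}. The extension $\Dcal$ is unique, because $\Scal$ retracts to $S_0$, and so it is symmetric.

The class $h$ restricts to $(3F+E,2E)$ on $(X,Y)$, and $\Ocal_\Scal(X)$ restricts to $(-E,E)$. By \eqref{eq:incl}, on $\Scal$ we have $h+[X]=3c_1(\Dcal)$ and $\lambda=2c[X]$. The remaining assertions follow.
\end{proof}

The next lemma allows us to recognize $\Scal$ from its central fibre.

\begin{lem}\label{lem:unique}
Let $\Wcal\subset\Bcal$ be a symmetric closed analytic subset of pure dimension $3$, flat over $\DD$. If its central fibre, as a cycle, is $mX+Y$ for some $m\ge 0$, then $\Wcal=\Scal$.
\end{lem}

\begin{proof}
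The class $[X]+[Y]$ is Hodge on all $B_t$. The class $[Y]$ of a subtorus is not Hodge on a simple $B_t$. So $X$ and $Y$ have equal multiplicities in the central fibre of each component of $\Wcal$. Hence $m=1$, and $\Wcal$ is irreducible over every small disc.

Let $W$ be the central fibre of the normalization $\Wcal^\nu$. It is connected. It is generically reduced and Cartier in a normal space, hence reduced. Its two components are finite and birational over $X$ and $Y$, hence isomorphic to them. By Grothendieck's connectedness theorem \cite[XIII, 2.1]{SGA2}, a Cartier divisor in a normal threefold cannot be disconnected by removing finitely many points. So the two components meet along a curve, which must map onto $E$. Thus every section of $\Ocal_W\subset\Ocal_X\oplus\Ocal_Y$ lies in $\Ocal_{S_0}$, i.e.\ $W=S_0$. It follows that $\Wcal^\nu=\Wcal$ is a flat deformation of $S_0$.

By \eqref{eq:h0N}, the translates of the $S_t$ fill a neighbourhood of $S_0$ in the relative Douady space, and they are distinct. So $\Wcal=\Scal+x(t)$, with $x(0)=0$. By symmetry $x(t)=-x(t)$, hence $x(t)=0$.
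\end{proof}

\section{Construction of the fourfolds}\label{sec:constr}

This section contains the proof of:

\begin{thm}\label{thm:main}
There is a $5$--dimensional family of polarized abelian eightfolds whose very general member $A$ is simple and admits a Lagrangian immersion $f:L\to A$ of a smooth connected projective fourfold. The map $f$ is an embedding except for $40$ transverse double points. The cotangent bundle of $L$ is ample, and $L$ has invariants $q=8,\ \chi=28,\ K^4=10752,\ e=384$.
\end{thm}

Let $y_0,y_1:\Bcal\times_\DD\Bcal\to\Bcal$ be the projections, and set
\[
y_2=-\zeta y_0-\zeta^2y_1,\qquad y_3=\zeta^2y_0-\zeta y_1 .
\]
The automorphisms $j=(y_1,-y_0)$, $g=(y_2,-y_3)$ and $\tau=(y_1,y_2)$ transform the quadruple $(y_0,y_1,y_2,y_3)$ respectively into
\begin{equation}\label{eq:sym}
(y_1,-y_0,y_3,-y_2),\qquad (y_2,-y_3,-y_0,y_1),\qquad (y_1,y_2,y_0,y_3).
\end{equation}
So, up to sign, they generate all even permutations of the $y_i$. For a smooth fibre $S\subset B$ we consider the two copies of $S\times S$ in $B\times B$ given by
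\[
V_1=\{y_0,y_1\in S\},\qquad V_2=\{y_2,y_3\in S\}.
\]
They are preserved by $j$ and exchanged by $g$. We write $h_i=y_i^*h$ and introduce the $(1,1)$--classes
\[
s=\frac{h_0+h_1}3,\qquad \kappa=\frac{h_2+h_3-h_0-h_1}3,\qquad \pi=\kappa-s,\qquad H=\frac13\sum_{i=0}^3h_i=3s+\pi .
\]
One has $j^*\kappa=\kappa$, $g^*\kappa=-\kappa$ and $g^*H=H$.

We first work on the central fibre, where we write $a=y_0$ and $b=y_1$. Then
\begin{equation}\label{eq:coord}
-y_2=(a_2+b_3,\,a_3+b_1,\,a_1+b_2),\qquad y_3=(a_3-b_2,\,a_1-b_3,\,a_2-b_1).
\end{equation}
Put $\langle x,y\rangle=(x+y)^*\theta-x^*\theta-y^*\theta$. From \eqref{eq:coord} we get $\pi=\langle a_1,b_2\rangle-\langle a_2,b_1\rangle$. So $\pi$ is the class of a line bundle $\Pcal$ on $\Bcal\times_\DD\Bcal$, trivial along the two zero sections, which identifies $\Bcal$ with its dual. For $x\in J$ set $P_x=\Ocal_J((C+x)-C)$; if $x\in C$, it restricts to $\Ocal_C(x-o)$ on $C$. The restriction of $\Pcal$ to $B_0\times\{b\}$ is
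\[
\Pcal_b=a_1^*P_{-b_2}\otimes a_2^*P_{b_1},\qquad\text{and}\qquad \Pcal_b|_Y=P_{b_3},
\]
where $Y$ is identified with $J$ by $a_1$.

For $0\le i\le3$, let $Q_i\subset B_0\times B_0$ be the set where $y_i\in Y$ and $y_k\in X$ for all $k\neq i$. By \eqref{eq:coord},
\begin{align*}
Q_0&=\{a\in Y,\ b\in X,\ a_1\in C+b_3\}, & Q_2&=\{a,b\in X,\ a_1=-b_2\},\\
Q_1&=\{a\in X,\ b\in Y,\ a_3\in C-b_1\}, & Q_3&=\{a,b\in X,\ a_2=b_1\}.
\end{align*}
The coordinates $a_1,a_2,b_2$ identify $Q_3$ with $C^3$. Then $y_0,y_1,y_2:Q_3\to X$ are the three projections to $C^2$, and $y_3:Q_3\to Y$ is, up to sign, the sum map $C^3\to J$. The general fibre of the sum map is the pull--back to $C^2$ of a general translate of $C$. It is smooth, nef and big, hence irreducible. By \eqref{eq:sym}, the same description holds for every $Q_i$.

We show that the union of these four threefolds survives when $S_0$ is smoothed.

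\begin{lem}\label{lem:FM}
Let $t\neq0$ and $S=S_t$. Then $h^0(S,D\otimes\Pcal_b)=1$ for all $b\in S$. The corresponding curves are the fibres of $y_1:Z_t\to S$, where $Z_t$ is a divisor of class $\kappa|_{V_1}$ on $V_1=S\times S$.
\end{lem}

\begin{proof}
View $\Dcal$ as a sheaf on $\Bcal$, and consider its relative Fourier--Mukai transform \cite{Mukai}
\[
\Gcal=Ry_{1*}(y_0^*\Dcal\otimes\Pcal)[2].
\]
On the central fibre we have the exact sequence
\begin{equation}\label{eq:seqD}
0\to\Ocal_Y\to\Dcal|_{S_0}\to\Ocal_X(F)\to0 .
\end{equation}
The transform of $\Ocal_J$ is the skyscraper sheaf at the origin, in degree $2$. So the transform of $\Ocal_Y$ is a line bundle on $\{b_3=0\}=Y$, in degree $2$. By Riemann's theorem, the transform of $\Ocal_C(o)$ is a line bundle on the theta divisor $C$, in degree $1$. So, by the K\"unneth formula, the transform of $\Ocal_X(F)$ is a line bundle on $X$, in degree $2$.

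Thus the derived restriction of $\Gcal$ to $B_0$ is a Cohen--Macaulay sheaf with cycle $X+Y$. It follows that $\Gcal$ is a Cohen--Macaulay sheaf, flat over $\DD$, of generic length one along its support. It is symmetric, because $\Dcal$ is. By Lemma \ref{lem:unique} its support is $\Scal$, and since $\Scal$ is smooth, $\Gcal$ is a line bundle on $\Scal$.

Let $G=\Gcal|_S$. By base change $h^2(S,D\otimes\Pcal_b)=1$ for all $b\in S$. As $D^{\otimes 2}=K_S$ and $S=-S$, Serre duality gives the first assertion. By relative duality, the direct image of $(y_0^*D\otimes\Pcal)|_{S\times S}$ under $y_1$ is the dual of $(-1)^*G\cong G$. Hence $Z_t$ is a divisor of $y_0^*D\otimes y_1^*G\otimes\Pcal$.

Relative duality for $S\times B_t\to B_t$ gives
\[
G^{-1}\otimes K_S\cong\mathcal Ext^2(G,\Ocal_{B_t})\cong(-1)^*G\cong G .
\]
So $c_1(G)=c_1(D)$ rationally, and $[Z_t]=s+\pi=\kappa$ by Lemma \ref{lem:half}.
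\end{proof}

The $Z_t$ are the zero loci of the evaluation map for $(y_0^*\Dcal\otimes\Pcal)|_{\Scal\times_\DD\Scal}$ relative to $y_1$, which is defined over the whole disc. So the closure $\Zcal$ of their union is analytic. It is symmetric and flat over $\DD$.

\begin{lem}\label{lem:limit}
The central fibre of $\Zcal$, as a cycle, is $Q_0+Q_1+Q_2+Q_3$.
\end{lem}

\begin{proof}
Let $b\in X-E$. Then $\Pcal_b|_Y$ has no cohomology, so by \eqref{eq:seqD} the bundle $\Dcal|_{S_0}\otimes\Pcal_b$ has a unique section up to scalars. On $X$ it vanishes on $\{a_1=-b_2\}\cup\{a_2=b_1\}$. It is non--zero on $E$, hence on $Y$, where it vanishes on $C+b_3$. Call $\Gamma_b$ the union of these three curves.

Let $b\in Y-E$. Here we use $\Dcal(Y)$, which agrees with $\Dcal$ for $t\neq0$, and the sequence
\[
0\to\Ocal_X(F)\to\Dcal(Y)|_{S_0}\to\Ocal_Y\to0 .
\]
Now $\Ocal_X(F)\otimes\Pcal_b$ has no cohomology, so $\Dcal(Y)|_{S_0}\otimes\Pcal_b$ has a unique section up to scalars. This bundle is trivial on $Y$ and is $a_3^*\Ocal_J(C-b_1)$ on $X$. The curve $\Gamma_b=\{a\in X: a_3\in C-b_1\}$ misses $E$, so it is the divisor of the section.

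In both cases $h^0$ is constant near $b$ in $\Scal$. Hence the section extends to a neighbourhood, over which $\Zcal$ is a flat family of curves with fibre $\Gamma_b$ at $b$. So the central cycle of $\Zcal$ is $\sum Q_i+R$, where $R$ is effective and its components are of the form $X\times(\text{curve})$ or $Y\times(\text{curve})$. Then $R\cdot h_0h_1^2=0$. The classes of $Z_t$ and of $\sum Q_i$ are $j$--invariant, so also $R\cdot h_0^2h_1=0$. This forces $R=0$.
\end{proof}

\begin{lem}\label{lem:both}
For $t\neq 0$ one has $Z_t\subset V_1\cap V_2$.
\end{lem}

\begin{proof}
Let $i=2$ or $3$ and $\Wcal=y_i(\Zcal)$. Its central fibre is supported on $y_i(\bigcup Q_k)=X\cup Y$. Each component of $\Zcal$ contains some $Q_k$, and $y_i(Q_k)$ is a surface. So $\Wcal$ has pure dimension $3$. It is symmetric and flat over $\DD$.

Consider the surjection of normalizations $\Zcal^\nu\to\Wcal^\nu$. Let $Y'$ be a component of the central fibre of $\Wcal^\nu$ lying over $Y$. It is dominated by a component of the central fibre of $\Zcal^\nu$, which can only be the one birational to $Q_i$. So $Y'$ is unique. By Lemma \ref{lem:limit}, $t$ vanishes simply along it. Moreover $Y'\to Y$ is birational, because $Q_i\to Y$ has irreducible general fibre. Hence $Y$ has multiplicity one in the central fibre of $\Wcal$, and $\Wcal=\Scal$ by Lemma \ref{lem:unique}.
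\end{proof}

We now take $t$ very general, and write $S,B,Z$ for $S_t,B_t,Z_t$.

\begin{lem}\label{lem:clean}
The threefold $Z$ is smooth and is a connected component of the scheme $V_1\cap V_2$. One has $g(Z)=Z$, and the class of $Z$ in $V_2$ is $-\kappa|_{V_2}$.
\end{lem}

\begin{proof}
We claim that $V_1$ and $V_2$ have distinct tangent spaces at every common point $z$. Suppose that both are equal to $T$. Since $V_1$ and $V_2$ are products, $T$ is stable under the reflections $r=(y_0,-y_1)$ and $r'=g^{-1}rg$. One computes
\[
rr'=\zeta-\zeta^2-2j,\qquad r'r=\zeta-\zeta^2+2j .
\]
So $T$ is stable under $r$, $j$ and $\zeta$, that is $T=\Pi\oplus\Pi$ with $\zeta\Pi=\Pi$. Then $S$ has tangent plane $\Pi$ at each of the four points $x_i=y_i(z)$. By Lemma \ref{lem:gauss}(i), $x_i=\pm x_0$ for all $i$.

If $x_1=x_0$ then $x_3=(\zeta^2-\zeta)x_0$, and if $x_1=-x_0$ then $x_2=(\zeta^2-\zeta)x_0$. In either case $(\zeta^2-\zeta)x_0=\pm x_0$. Since $\zeta^2-\zeta-1=2\zeta^2$ and $\zeta^2-\zeta+1=-2\zeta$, we get $2x_0=0$. Now $\zeta\Pi=\Pi$ contradicts Lemma \ref{lem:gauss}(ii), and the claim is proved.

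Thus the Zariski tangent spaces of $V_1\cap V_2$ have dimension at most $3$, and $V_1\cap V_2$ is a smooth threefold along $Z$. The divisor $Z$ is reduced by Lemma \ref{lem:limit}. It is connected, because the fibres of $y_1:Z\to S$ are ample curves. This proves the first assertion.

Also $g(Z)$ is a connected component of $V_1\cap V_2$ and a divisor on $V_1$. It contains a curve lying in some $S\times\{b\}$, so it meets $Z$. Hence $g(Z)=Z$, and we conclude because $g^*\kappa=-\kappa$.
\end{proof}

\begin{lem}\label{lem:lef}
The restriction $H^1(V_1,\QQ)\to H^1(Z,\QQ)$ is an isomorphism.
\end{lem}

\begin{proof}
The map is injective, since $y_1:Z\to S$ is onto and its fibres are ample curves on $S$. So it suffices to show that $I_t=H^1(Z_t,\QQ)/y_1^*H^1(S_t,\QQ)$ has dimension at most $8$. The $I_t$ form a variation of Hodge structure on the punctured disc, and $I_t$ injects into the $H^1$ of any smooth fibre of $y_1:Z_t\to S_t$. We restrict $\Zcal\to\Scal$ to two sections of $\Scal\to\DD$.

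First take a section through a general $b\in Y$. The curve $\Gamma_b$ is smooth, so $I_t$ has trivial monodromy. Its limit $I$ is therefore pure of weight $1$.

Next take a general section through a very general $b\in X$. Now $\Gamma_b$ is a nodal curve, namely a cycle of three copies of $C$, and $I$ embeds in the mixed Hodge structure $H^1(\Gamma_b,\QQ)$. So it defines an abelian subvariety of $\operatorname{Pic}^0(\Gamma_b)$, which is an extension of $J^3$ by $\CC^*$. The two nodes on the component $\{a_2=b_1\}$ are at $a_1=-b_1$ and $a_1=-b_2$, and their difference is not torsion. Hence the extension does not split up to isogeny, and the abelian subvariety does not map onto $J^3$. As $J$ is simple, it has dimension at most $4$.
\end{proof}

The next lemma serves only to determine the singularities and the invariants.

\begin{lem}\label{lem:forty}
One has $e(Z)=-128$. Off $Z$, the fourfolds $V_1$ and $V_2$ meet transversally at exactly $40$ points.
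\end{lem}

\begin{proof}
We compute on $V_1$. Since $D^2=4$, we have $s^4=96$. Monomials in $s,\pi$ which are odd in $\pi$ have degree zero, because $r$ preserves $V_1$ and $s$, and changes the sign of $\pi$. From $g(Z)=Z$ we get $Z\cdot\kappa^3=Z\cdot\kappa H^2=0$, that is
\[
96+6s^2\pi^2+\pi^4=0,\qquad 864+22s^2\pi^2+\pi^4=0 .
\]
Therefore
\begin{equation}\label{eq:numbers}
s^4=96,\qquad s^2\pi^2=-48,\qquad \pi^4=192 .
\end{equation}
As $K_S=2D$ and $e(S)=8=2D^2$, the total Chern class of $V_1$ is $\exp(-2s)$. By adjunction
\[
e(Z)=-\tfrac43s^3\kappa-2s^2\kappa^2-2s\kappa^3-\kappa^4=-128-96+96-0=-128 .
\]
The excess bundle along $Z$ is $\Omega^1_Z$, as for any clean intersection of Lagrangian submanifolds (see \eqref{eq:sum} below). So $Z$ contributes $128$ to $V_1\cdot V_2$.

Next, $V_1\cdot V_2=\prod_{i=0}^3y_i^*([X]+[Y])$, with $[X]=\theta_1\theta_2$. By \eqref{eq:sym}, a term of this product depends only on the number $k$ of factors $[Y]$ in it. Call it $n_k$. We use \eqref{eq:coord}.

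On $Y\times Y$, with $a=(x,-x,0)$ and $b=(z,-z,0)$, one has $y_2=(x,-z,z-x)$ and $y_3=(z,x,-x-z)$. Hence $n_2=4$, $n_3=2$, $n_4=16$.

On $B_0\times Y\cong J^3$, with coordinates $a_1,a_2,a_3+b_1$, the product of the three pull--backs of $[X]$ contains $\theta^2$ in each coordinate. Hence $n_1=8$.

Finally, $n_0$ is the product of the pull--backs of $\theta$ by $a_1,a_2,b_1,b_2$ and by the four linear combinations of them given by the rows of
\[
\begin{pmatrix}
0&1&-1&-1\\ -1&-1&1&0\\ -1&-1&0&-1\\ 1&0&1&1
\end{pmatrix}.
\]
Writing $\theta$ as a sum of two decomposable forms, we see that $n_0=\sum(\Delta\Delta')^2$, where $\Delta$ runs over all minors of this matrix and $\Delta'$ is the complementary minor. The minors of order $0,1,2,3,4$ contribute $1,12,62,12,1$. So $n_0=88$, and
\[
V_1\cdot V_2=88+4\cdot8+6\cdot4+4\cdot2+16=168 .
\]

Let $x\in S$ be one of the $40$ points with $2x=0$, and let $\Pi=T_xS$. All the $y_i$ take the value $x$ at $(x,x)$, so $(x,x)\in V_1\cap V_2$. If $(v_0,v_1)\in\Pi\oplus\Pi$ is tangent to $V_2$, then, using $\zeta^2=-1-\zeta$, we find $\zeta(v_0\pm v_1)\in\Pi$. By Lemma \ref{lem:gauss}(ii), $v_0=v_1=0$. So we have $40$ transverse intersection points.

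The difference map $V_1\times V_2\to B\times B$ is generically finite of degree $168$. The contribution of a connected component of $V_1\cap V_2$ is a local degree of the finite part of its Stein factorization, so it is positive. Since $168=128+40$, there is no further component.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $\lambda\in\Lambda_0$ put $\tilde\lambda=y_0^*\lambda+y_1^*\lambda$. The identity $y_0^2+y_1^2+y_2^2+y_3^2=0$ holds between quadratic forms over $\mathbb Z[\zeta]$. So \eqref{eq:bilinear} gives
\begin{equation}\label{eq:sum}
\tilde\lambda=-y_2^*\lambda-y_3^*\lambda .
\end{equation}
By Lemma \ref{lem:half}, $\tilde\lambda$ restricts to zero on both $V_1$ and $V_2$. If $\lambda$ spans $\Lambda_0^{2,0}\subset H^{2,0}(B)$, then $\tilde\lambda$ is a symplectic form on $B\times B$ for which $V_1$ and $V_2$ are Lagrangian. Consider the Hodge structure of rank $7$
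\[
\Lambda=\{\tilde\lambda+c\kappa : \lambda\in\Lambda_0,\ c\in\QQ\}\subset H^2(B\times B,\QQ).
\]

We check that Lemma \ref{lem:cliff} applies to $(B\times B,H,\Lambda)$. Use $h_0+h_1$ to identify alternating forms with endomorphisms. Let $\rho$ correspond to $\tilde\lambda$, and set $\mu=(\zeta-\zeta^2)j$. Then $\rho^2$ is a scalar and $\mu^2=3$. Moreover $\rho\mu=-\mu\rho$ by \eqref{eq:bilinear}. The form $h_2+h_3$ corresponds to $2+\mu$, so $3\kappa$ corresponds to $1+\mu$ and $3H$ to $3+\mu$. Hence
\[
H^{-1}(\tilde\lambda+c\kappa)=\tfrac12(3-\mu)\rho+\tfrac c3\,\mu ,
\]
whose square is the scalar $\frac32\rho^2+\frac13c^2$. We obtain a family $\Acal\to M$ of polarized abelian eightfolds with $5$ moduli, whose very general member is simple.

Next we apply Proposition \ref{prop:smooth} to $V_1,V_2,Z$, as Lemma \ref{lem:clean} allows. Condition (i) is Lemma \ref{lem:lef}. Condition (ii) holds because $N_{Z|V_1}$ has degree $D^2=4$ on the fibres of $y_1:Z\to S$. As for (iii), the class $\tilde\lambda+c\kappa$ restricts to $c[Z]$ on $V_1$ and to $-c[Z]$ on $V_2$, by Lemmas \ref{lem:FM} and \ref{lem:clean}. The function $c$ has non--zero differential at the base point of $M$, since the tangent space there is $\Lambda^{1,1}$, which contains $\kappa$.

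So $V=V_1\cup_ZV_2$ deforms over $M$, and the general deformation is a smooth connected fourfold $L$ with a Lagrangian immersion $f:L\to A$. Since $f$ is finite, $L$ is projective. By Lemma \ref{lem:forty}, the unramified map $V\to B\times B$ is an embedding except for $40$ transverse double points, which lie off $Z$. Hence $f$ is also an embedding except for $40$ transverse double points.

Assume $A$ is simple. The bundle $\Omega^1_L$ is isomorphic to the normal bundle of $f$, a quotient of $f^*T_A$. If it were not ample, it would have a trivial quotient on some curve, by Gieseker's lemma \cite[Proposition 6.1.7]{Laz}. Then a non--zero $1$--form of $A$ would vanish on this curve. This is impossible, because every curve generates $A$.

It remains to compute the invariants. By Lemma \ref{lem:lef} we have $h^1(\Ocal_V)=8$, so $q(L)\le8$. Equality holds because $f(L)$ generates $A$. The dualizing sheaf of $V$ has class $2s+\kappa=H$ on $V_1$, and by symmetry also on $V_2$. The Todd class of $V_1$ is $\exp(-s)$. Using \eqref{eq:numbers}, we get
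\begin{align*}
K_L^4&=2(3s+\pi)^4=10752,\\
\chi(\Ocal_L)&=\chi(\Ocal_{V_2})+\chi(\Ocal_{V_1}(-Z))=4+\tfrac1{24}(2s+\pi)^4=28,\\
e(L)&=e(V_1)+e(V_2)-2e(Z)=384. \qedhere
\end{align*}
\end{proof}

\begin{rem}
The eightfolds $A$ are of the $\mathfrak{so}(7)$--type studied by van Geemen and Verra \cite{vGV}, who point out that these specialize to squares of Weil fourfolds. The whole of $\Lambda$ restricts to zero on $L$, because the symplectic classes parametrized by $M$ span $\Lambda_\CC$. So the cup product $\wedge^2H^1(L,\QQ)\to H^2(L,\QQ)$ has a kernel of dimension at least $7$. Hence the second quotient of the lower central series of $\pi_1(L)$ has rank at least $7$ (see \cite{ABCKT}), and $\pi_1(L)$ is not virtually abelian. Yet $L$ has no irrational pencil, since its Albanese variety is simple and its Albanese map is finite.
\end{rem}

\end{document}
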